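\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{float}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rn}{\{0,1\}}
\newcommand{\gaf}{\textsc{Gaf}}
\newcommand{\dsm}{\mathsf{D}^{||}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\def\polylog{\operatorname{polylog}}
\def\vol{\operatorname{vol}}

\title{\bf Generalized Addressing over Abelian Groups with Many Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Generalized Addressing Function of a group $G$ of order $n$ takes a table $A : G \to \rn$ and $k$ addresses $x_1,\dots,x_k \in G$, and returns $A(x_1+\dots+x_k)$. Each of these $k+1$ inputs is hidden from one player, and every player sends a single message to a referee. For every group, the cost of this task is $\Omega(n^{1/k}/k)$.

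For $G = \Z_2^m$, it has been known since the 1990s that constantly many players achieve cost $n^{\eps}$ and that $O(\log n)$ players achieve cost $\polylog(n)$. Both statements were left open for the cyclic group $\Z_n$, where the problem is the classical shift function. There, Ambainis \cite{Amb96} obtained cost $n^{\eps}$ with $(\log n)^{c(\eps)}$ players.

We prove both statements for \emph{every} finite abelian group. Our first protocol has cost $O(k^3 \log n) \cdot n^{12(\ln k/k)^{2/3}}$. Our second one has cost $O(\log^2 n \log\log n)$ with $O(\log n)$ players, and this number of players is optimal for polylogarithmic cost up to a factor $O(\log\log n)$. For groups of bounded exponent, such as $\Z_6^m$, we lower the power of $n$ to $\polylog(k)/k$, which nearly matches the lower bound. All protocols are deterministic.

\bigbreak\noindent{\bf Keywords:} Communication complexity, Number On the Forehead model, Simultaneous messages, Generalized Addressing Function, Shift function.
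\end{abstract}


\section{Introduction}

\subsection{Simultaneous messages and the addressing function}

In the \emph{Number On the Forehead} (NOF) model of Chandra, Furst and Lipton \cite{CFL83}, the input is divided into as many parts as there are players, and each player sees all parts but one. In the \emph{simultaneous} version of the model \cite{NW93,BKL95,PRS97}, there is no interaction. Each player writes one message, and a referee who sees no input must deduce the answer from these messages. The cost of a protocol is the worst-case total length of the messages. We write $\dsm(F)$ for the least cost of a deterministic simultaneous protocol for $F$. Local computation is free.

The model is studied largely for its links with circuit complexity. Strong lower bounds for three players would give size-depth trade-offs \cite{Val77,NW93,PRS97}, and strong lower bounds for polylogarithmically many players would give lower bounds against $\mathsf{ACC}^0$ \cite{HG91,BT94,BGKL04}. One of its basic test cases is the following function.

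\begin{definition}
Let $G$ be an abelian group of order $n \geq 2$ and let $k \geq 2$. The \emph{Generalized Addressing Function} is
\[ \gaf_{G,k}(A,x_1,\dots,x_k) = A(x_1+\dots+x_k), \qquad A : G \to \rn, \quad x_1,\dots,x_k \in G. \]
Player $0$ sees everything except $A$. For $1 \leq t \leq k$, player $t$ sees everything except $x_t$.
\end{definition}

Here $k$ counts the addresses, so there are $k+1$ players. The same function is denoted $\gaf_{G,k+1}$ in \cite{BGKL04}. It is easy when interaction is allowed, since player $0$ can announce the sum and player $1$ can reply with the table entry. Without interaction, Babai, G\'al, Kimmel and Lokam \cite{BKL95,BGKL04} proved that every group satisfies
\begin{equation}
  \label{Eq:lower}
  \dsm(\gaf_{G,k}) = \Omega\big(n^{1/k}/k\big).
\end{equation}
Pudl\'ak, R\"odl and Sgall \cite{PRS97} independently obtained such a bound for cyclic groups.

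\subsection{The gap between $\Z_2^m$ and $\Z_n$}

For $G = \Z_2^m$, the bound (\ref{Eq:lower}) is not far from the truth. The protocol of \cite{BGKL04} has cost $n^{O(\log k/k)}$ for constant $k$, and cost $\polylog(n)$ for $k \geq \log n$. Ambainis and Lokam \cite{AL00} later improved the constant in the exponent. These protocols use the fact that every table on $\Z_2^m$ is a polynomial of degree at most $m$ in the bits of the addresses.

Carries destroy this property in $\Z_n$, and the known protocols are much weaker. Pudl\'ak, R\"odl and Sgall \cite{PRS97} saved a polylogarithmic factor with constantly many players, and reached $O(n^{6/7})$ with $O(\log n)$ players. Ambainis \cite{Amb96} obtained $n/2^{\Omega(\sqrt{\log n})}$ for three players, and $O(n^{\eps})$ for $(\log n)^{c(\eps)}$ players. The contrast between the two groups is pointed out in \cite{BGKL04}, and it leaves two questions.
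\begin{enumerate}
  \item[(Q1)] For every $\eps > 0$, does a constant number of players achieve cost $O(n^{\eps})$ over $\Z_n$?
  \item[(Q2)] Do polylogarithmically many players achieve cost $\polylog(n)$ over $\Z_n$?
\end{enumerate}
A negative answer to (Q2) would have broken the so-called $\log n$ barrier, that is, it would have given an explicit function that remains hard for polylogarithmically many players.

The problem is related to private information retrieval, where Ball, Podolskii and Prior \cite{BPP26} recently obtained quasi-polylogarithmic communication with two servers. Their construction does not directly apply here. It relies on a client who prepares correlated queries, whereas the views of our players are dictated by the addresses.

\subsection{Summary of Results and Comparison to Previous Protocols}

\subparagraph*{Our results} We answer both questions positively, for all finite abelian groups. Theorem~\ref{Thm:const} gives a protocol of cost $O(k^3\log n) \cdot n^{12(\ln k/k)^{2/3}}$, which settles (Q1). Theorem~\ref{Thm:log} gives a protocol of cost $O(\log^2 n\log\log n)$ for $k \geq 1600\ln(2n)$, which settles (Q2). We do not determine the optimal power of $n$ for $\Z_n$: it lies between $1/k$ and $O((\log k/k)^{2/3})$. For groups of bounded exponent, Theorem~\ref{Thm:bounded} determines it up to a factor $\polylog(k)$. Table~\ref{Tab:summary} compares these bounds with earlier ones.

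\begin{table}[H]
  \centering
  {\renewcommand{\arraystretch}{1.25}
  \begin{tabular}{|l|l|l|l|}
    \hline
    & Groups & Number of players & Cost \\ \hline
    Babai et al.\ \cite{BGKL04} & $\Z_2^m$ & constant & $n^{O(\log k/k)}$ \\
    & $\Z_2^m$ & $O(\log n)$ & $\polylog(n)$ \\ \hline
    Pudl\'ak et al.\ \cite{PRS97} & $\Z_n$ & constant & $n/\polylog(n)$ \\
    & $\Z_n$ & $O(\log n)$ & $O(n^{6/7})$ \\ \hline
    Ambainis \cite{Amb96} & $\Z_n$ & $3$ & $n/2^{\Omega(\sqrt{\log n})}$ \\
    & $\Z_n$ & $(\log n)^{c(\eps)}$ & $O(n^{\eps})$ \\ \hline
    \textbf{Theorem \ref{Thm:const}} & all abelian & constant & $n^{O((\log k/k)^{2/3})}$ \\
    \textbf{Theorem \ref{Thm:log}} & all abelian & $O(\log n)$ & $O(\log^2 n\log\log n)$ \\
    \textbf{Theorem \ref{Thm:bounded}} & abelian, bounded exponent & constant & $n^{\polylog(k)/k}$ \\ \hline
  \end{tabular}}
  \caption{Deterministic simultaneous protocols for $\gaf_{G,k}$, where $n = |G|$.}
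  \label{Tab:summary}
\end{table}

\noindent\underline{Splitting a polynomial.} Write each address with $m = O(\log n)$ bits. If the answer is a polynomial of degree $\delta km$ in these bits, then every monomial has at most $\delta m$ variables from some address. The player who misses that address can summarize all such monomials by $2^{O(\delta m\log(1/\delta))}$ coefficients. This argument is due to \cite{BGKL04}. Our task is to find a polynomial with small $\delta$ in the presence of carries.

\medskip
\noindent\underline{Agreeing on a center.} We add the bit vectors of the addresses without carries, which gives a point $w \in \Z^m$. Near any center $c$, the table agrees with a polynomial whose degree is proportional to the distance from $c$. One could shift the addresses at random and let $c$ be the mean of $w$, as is done in the probabilistic polynomials of Srinivasan \cite{Sri13} and of Alman and Williams \cite{AW15}. The distance would then be about $\sqrt{k}$ per coordinate.

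We use a closer center, at distance $q \approx k^{1/3}$ per coordinate. Such a center depends on $w$, which none of the players $1,\dots,k$ knows. However, each of them knows $w$ up to a $0/1$ vector. We show that this narrows the center down to a list of about $e^{m/q^2}$ candidates, and the player answers for all of them. The exponent is $m/q^2$ rather than $m/q$ because we use Euclidean balls. The same quadratic gain underlies Raz's counterexample to strong parallel repetition \cite{Raz11} and the spherical cubes of Kindler, O'Donnell, Rao and Wigderson \cite{KORW08}.

\medskip
\noindent\underline{Concentration of phases.} With $O(\log n)$ players, we expand the table into characters. A character of the sum is a product of $k$ phases. After a random rotation, the sum of the $k$ angles is small compared with $k$, and the Taylor polynomial of degree $k-1$ is accurate. Each of its monomials avoids one address altogether. This is an analytic version of the shift-and-concentrate method of \cite{Sri13,AW15}.

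\medskip
\noindent\underline{One prime at a time.} For a group of bounded exponent, we treat the Sylow subgroups in turn. Each step produces an integer of controlled size, which the next step computes modulo a larger power of another prime. The nesting comes from the modulus amplification of Yao, Beigel and Tarui \cite{Yao90,BT94}. The devices of reading a bounded integer off its residue, and of absorbing the inputs of surplus players into the function, appear in Hamoudi's simultaneous protocol for composed functions \cite{Ham18}.


\section{Polynomial Representations for Functions of a Sum}
\label{Sec:poly}

Throughout, $\log$ is in base $2$ and $\N = \{0,1,2,\dots\}$. For $\beta \in \N^m$ we put $|\beta| = \beta_1+\dots+\beta_m$. We first replace the group by a lattice.

\begin{lemma}
  \label{Lem:lift}
  For every abelian group $G$ of order $n \geq 2$, there are an integer $1 \leq m \leq 2\log n$ and a homomorphism $\pi : \Z^m \to G$ such that $\pi(\rn^m) = G$.
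\end{lemma}

\begin{proof}
  Decompose $G$ into cyclic groups $\Z_a$ with $a \geq 2$. For each of them, use $\lceil\log a\rceil \leq 2\log a$ basis vectors, and map these to $1,2,4,\dots \in \Z_a$.
\end{proof}

Fix once and for all a preimage in $\rn^m$ of each element of $G$. Let $u_t$ be the preimage of $x_t$, and define
\begin{equation}
  \label{Eq:lift}
  u = (u_1,\dots,u_k), \qquad w = u_1+\dots+u_k \in \{0,\dots,k\}^m, \qquad F = A\circ\pi : \Z^m \to \rn .
\end{equation}
The value to be computed is $F(w)$. A player $t \geq 1$ knows $F$ and all the $u_s$ with $s \neq t$. The referee knows $u$ if player $0$ sends her the addresses, which takes $k\lceil\log n\rceil$ bits.

We say that $P : \rn^{km} \to \Z$ has \emph{degree at most $D$} if it is the restriction of a rational polynomial of total degree at most $D$. The multilinear expansion of $P$ then has degree at most $D$, and its coefficients are integers by M\"obius inversion. The next lemma is the protocol of \cite{BGKL04}, in the form that we need.

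\begin{lemma}
  \label{Lem:split}
  Let $\delta > 0$, let $B \geq 2$ be an integer, and put $\Lambda = \sum_{j \leq \delta m}\binom{m}{j}$. Let $P : \rn^{km} \to \Z$ have degree at most $\delta km$. For each $t \in \{1,\dots,k\}$, one can compute $\Lambda$ residues modulo $B$ from $P$ and $(u_s)_{s \neq t}$, so that $P(u) \bmod B$ is obtained from $u$ and these $k\Lambda$ residues by a rule that does not depend on $P$. Moreover, $\Lambda \leq (e/\delta)^{\delta m}$ if $\delta \leq 1$.
\end{lemma}

\begin{proof}
  Each monomial of the multilinear expansion of $P$ contains at most $\delta m$ variables of $u_t$ for some $t$. Assign it to the least such $t$. Grouping the monomials gives
  \[ P(u) = \sum_{t=1}^k \ \sum_{\substack{I \subseteq \{1,\dots,m\} \\ |I| \leq \delta m}} P_{t,I}\big((u_s)_{s\neq t}\big) \prod_{i \in I} u_{t,i}, \]
  where the polynomials $P_{t,I}$ have integer coefficients. The residues for index $t$ are the values of the $P_{t,I}$ modulo $B$. Finally, if $\delta \leq 1$ then $\delta^{\delta m}\Lambda \leq \sum_j \binom{m}{j}\delta^j \leq e^{\delta m}$.
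\end{proof}

The function $F$ need not have low degree on the whole lattice. It does have low degree on every small ball.

\begin{lemma}
  \label{Lem:interp}
  Let $F : \Z^m \to \Z$, $c \in \Z^m$ and $R \in \N$. There is a rational polynomial $Q$ of total degree at most $2R$ that takes integer values on $\Z^m$ and satisfies $Q(v) = F(v)$ for all $v \in \Z^m$ with $\norm{v-c}_1 \leq R$.
\end{lemma}

\begin{proof}
  By translation, we may assume $c = 0$. List the integers as $z_0,z_1,z_2,\ldots = 0,1,-1,2,-2,\dots$, so that $j \leq 2|z_j|$ for all $j$. Define $N_j(X) = \frac{1}{j!}\prod_{i<j}(X-z_i)$. For $j \geq 1$, the numbers $z_0,\dots,z_{j-1}$ form an interval of integers, and $z_j$ is adjacent to it. Hence every $N_j$ is integer-valued, $N_j(z_i) = 0$ for $i<j$, and $N_j(z_j) = \pm 1$.

  For $\beta \in \N^m$, put $z_\beta = (z_{\beta_1},\dots,z_{\beta_m})$ and $N_\beta(X) = \prod_i N_{\beta_i}(X_i)$. Then $N_\beta(z_\gamma) = 0$ unless $\beta \leq \gamma$ in every coordinate, and $N_\beta(z_\beta) = \pm 1$. When its indices are sorted by size, the matrix $(N_\beta(z_\gamma))_{|\beta|,|\gamma| \leq 2R}$ is therefore triangular with diagonal entries $\pm 1$, so it is invertible over $\Z$. It follows that some integer combination $Q$ of the $N_\beta$ with $|\beta| \leq 2R$ agrees with $F$ at all points $z_\gamma$ with $|\gamma| \leq 2R$. Since $|\gamma| \leq 2\norm{z_\gamma}_1$, these points include every $v$ with $\norm{v}_1 \leq R$.
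\end{proof}


\section{Simultaneous Protocols for All Abelian Groups}

The protocol for (Q1) has two parts. Section~\ref{Sec:cover} lets the players find a common center without communicating, and Section~\ref{Sec:interp} interpolates the table around this center. Section~\ref{Sec:phase} answers (Q2) by a separate argument.

\subsection{The Covering part}
\label{Sec:cover}

Player $t$ knows the vector $w-u_t \in \{0,\dots,k-1\}^m$. The following lemma attaches a short list of centers to each such vector. The lists of the $k$ players always have a common element that is close to $w$.

\begin{lemma}
  \label{Lem:cover}
  Let $k \geq 2$ and $m \geq 1$ be integers, and let $q \geq 1$ be real. There are finite sets $L(v) \subset \R^m$, for $v \in \{0,\dots,k-1\}^m$, with the following properties.
  \begin{enumerate}
    \item[(i)] For every $v$, we have $|L(v)| \leq 24k^2m\,e^{m/q^2}$.
    \item[(ii)] For all $u_1,\dots,u_k \in \rn^m$ with sum $w$, there is a point $c \in \bigcap_{t=1}^k L(w-u_t)$ such that $\norm{w-c}_2 \leq q\sqrt{m}$.
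  \end{enumerate}
\end{lemma}

The centers are chosen at random, and $L(v)$ consists of those that lie in a ball around $v$. Moving the middle of a ball by $u_t$ increases the squared distance to a typical center by about $m$ at most, out of $q^2m$. It is thus enough to enlarge the volume by a factor of about $(1+1/q^2)^{m/2}$. The proof is given in Appendix~\ref{App:cover}.

\subsection{The Interpolation part}
\label{Sec:interp}

\begin{theorem}
  \label{Thm:const}
  For every abelian group $G$ of order $n \geq 2$ and every $k \geq 2$,
  \[ \dsm(\gaf_{G,k}) = O\Big(k^3\log n \cdot n^{12(\ln k/k)^{2/3}}\Big), \]
  where the hidden constant is absolute.
\end{theorem}

\begin{proof}
  Put $\eta = (\ln k/k)^{2/3}$. If $k \leq 4$ then $12\eta > 1$, and it suffices that player $1$ sends $A$ while player $0$ sends the sum of the addresses. Assume now that $k \geq 5$. We use the notation (\ref{Eq:lift}) and the parameters
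  \[ q = \Big(\frac{k}{\ln k}\Big)^{1/3}, \qquad R = \Big\lfloor \Big(q+\frac12\Big)m \Big\rfloor, \qquad \delta = \frac{3q}{k} = \frac{3}{(k^2\ln k)^{1/3}} . \]
  We have $q \geq 1$ and $1/q^2 = \eta$. We also have $\delta \leq 1$, because $k^2\ln k \geq 27$. The lists $L(v)$ of Lemma~\ref{Lem:cover}, each in a fixed order, are part of the protocol.

  For $c \in \R^m$, let $\bar c \in \Z^m$ be obtained by rounding each coordinate to a nearest integer. Let $Q_c$ be the polynomial that Lemma~\ref{Lem:interp} gives for $F$, $\bar c$ and $R$, and set $P_c(u) = Q_c(u_1+\dots+u_k)$. This function is integer-valued, and its degree is at most $2R \leq 3qm = \delta km$. It depends only on $A$ and $c$, so it is known to all the players $1,\dots,k$.

  The messages are as follows. Player $0$ sends the addresses. For each $c \in L(w-u_t)$, player $t$ sends the $\Lambda$ bits that Lemma~\ref{Lem:split} prescribes for $P_c$ and $B = 2$.

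  The referee knows $u$, so she knows the list of every player. She picks a center $c$ as in Lemma~\ref{Lem:cover}(ii). All the players $1,\dots,k$ have sent their bits for this center, so she can compute $P_c(u) \bmod 2$. By the Cauchy--Schwarz inequality,
  \[ \norm{w-\bar c}_1 \leq \sqrt{m}\norm{w-c}_2 + \frac m2 \leq \Big(q+\frac12\Big)m . \]
  The left-hand side is an integer, so it is at most $R$. Therefore $P_c(u) = Q_c(w) = F(w)$, which is the required bit.

  It remains to bound the cost. Since $e/\delta \leq k$ and $\delta\ln k = 3\eta$, we have $\Lambda \leq e^{3\eta m}$. Each player $t \geq 1$ thus sends at most $24k^2m\,e^{4\eta m}$ bits. Finally, $m \leq 2\log n$ gives $e^{4\eta m} \leq n^{8\eta\log e} \leq n^{12\eta}$.
\end{proof}

\begin{corollary}
  For every $\eps > 0$ there is a constant $k$ such that $\dsm(\gaf_{G,k}) = O_\eps(n^{\eps})$ for all abelian groups $G$ of order $n$, and in particular for $G = \Z_n$.
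\end{corollary}

\subsection{Logarithmically many players}
\label{Sec:phase}

For $k = \Theta(\log n)$, the bound of Theorem~\ref{Thm:const} is still superpolylogarithmic. The next protocol avoids the binary expansion of the addresses. We write $\ee(\theta) = e^{2\pi i\theta}$.

\begin{theorem}
  \label{Thm:log}
  Let $G$ be an abelian group of order $n \geq 2$. If $k \geq 1600\ln(2n)$, then
  \[ \dsm(\gaf_{G,k}) = O(\log^2 n\,\log\log (4n)). \]
\end{theorem}

\begin{proof}
  Let $k_0 = \lceil 1600\ln(2n)\rceil$. If $k > k_0$, the players $1,\dots,k_0$ all know the table $y \mapsto A(y+x_{k_0+1}+\dots+x_k)$. They use it in place of $A$, and the players $k_0+1,\dots,k$ stay silent. Hence we may assume that $k = k_0$.

  \textit{Rotations.} Let $r = (r_1,\dots,r_k) \in [0,1)^k$. For a character $\chi$ of $G$, define $\varphi_{\chi,t} \in [-1/2,1/2)$ by $\ee(\varphi_{\chi,t}) = \chi(x_t)\,\ee(r_t)$. With $y = x_1+\dots+x_k$, this gives
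  \begin{equation}
    \label{Eq:phase}
    \chi(y) = \ee\Big(-\sum_t r_t\Big)\,\ee\Big(\sum_t\varphi_{\chi,t}\Big).
  \end{equation}
  Call $r$ \emph{good} for $x = (x_1,\dots,x_k)$ if $|\sum_t\varphi_{\chi,t}| \leq k/40$ for all $n$ characters $\chi$. This notion does not involve $A$.

  Fix $x$ and $\chi$, and let $r$ be uniform. The $\varphi_{\chi,t}$ are then independent and uniform in $[-1/2,1/2)$. By Hoeffding's inequality, their sum exceeds $k/40$ in absolute value with probability at most $2e^{-k/800} \leq 1/(2n^2)$. So $r$ fails to be good for $x$ with probability at most $1/(2n)$.

  Now draw $k$ independent vectors $r^{(1)},\dots,r^{(k)}$. The probability that some $x \in G^k$ has no good vector among them is at most $n^k(2n)^{-k} < 1$. We fix $k$ vectors that contain a good one for every $x$.

  \textit{Expansion.} Consider the polynomial
  \[ E(X_1,\dots,X_k) = \sum_{j=0}^{k-1}\frac{\big(2\pi i(X_1+\dots+X_k)\big)^j}{j!}. \]
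  It has degree $k-1$, so we can write $E = E_1+\dots+E_k$ where $E_t$ does not involve $X_t$. Let $\varphi_\chi = (\varphi_{\chi,1},\dots,\varphi_{\chi,k})$. If $r$ is good, Taylor's theorem and the inequality $k! \geq (k/e)^k$ give
  \begin{equation}
    \label{Eq:taylor}
    \Big|\ee\Big(\sum_t\varphi_{\chi,t}\Big) - E(\varphi_\chi)\Big| \leq \frac{(\pi k/20)^k}{k!} \leq \Big(\frac{e\pi}{20}\Big)^k \leq 2^{-k}.
  \end{equation}
  Write $A = \sum_\chi\widehat A(\chi)\chi$, and note that $|\widehat A(\chi)| \leq 1$. Define
  \[ S_t(r) = \operatorname{Re}\Big[\ee\Big(-\sum_s r_s\Big)\sum_\chi\widehat A(\chi)\,E_t(\varphi_\chi)\Big]. \]
  This number does not depend on $x_t$, so player $t$ can compute it. By (\ref{Eq:phase}) and (\ref{Eq:taylor}), every good $r$ satisfies $|A(y)-\sum_t S_t(r)| \leq n2^{-k} \leq 1/16$.

  \textit{Protocol.} Player $0$ sends an index $\ell$ such that $r^{(\ell)}$ is good for $x$. For every $j \in \{1,\dots,k\}$, player $t$ rounds $4k\,S_t(r^{(j)})$ to a nearest integer and sends it modulo $8k$. The referee adds the $k$ residues with index $\ell$ and divides by $4k$. The result is congruent modulo $2$ to a real number whose distance from $A(y)$ is at most $\frac1{16}+k\cdot\frac{1}{8k} < \frac12$. This determines $A(y) \in \rn$.

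  The cost is $k^2\lceil\log 8k\rceil + \lceil\log k\rceil$, and $k = O(\log n)$.
\end{proof}

By (\ref{Eq:lower}), cost $\log^{c} n$ forces $(\log n)/k \leq c\log\log n+\log k+O(1)$. This locates the number of players at which the problem becomes easy.

\begin{corollary}
  For every fixed $c \geq 3$ and every abelian group $G$ of large enough order $n$, the least $k$ such that $\dsm(\gaf_{G,k}) \leq \log^c n$ is at least $\Omega_c(\log n/\log\log n)$ and at most $O(\log n)$.
\end{corollary}


\section{Simultaneous Protocol for Groups of Bounded Exponent}

When $G$ has bounded exponent, the function $F$ is periodic and no center is needed. For a $p$-group, the following standard lemma (see for instance \cite{Wil06}) gives a polynomial of low degree modulo any power of $p$. Let $\Delta_i$ be the forward difference in coordinate $i$, and put $\Delta^\beta = \prod_i\Delta_i^{\beta_i}$ and $\binom{v}{\beta} = \prod_i\binom{v_i}{\beta_i}$.

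\begin{lemma}
  \label{Lem:padic}
  Let $h$ be a power of a prime $p$, and let $f : \Z^\mu \to \Z$ have period $h$ in each coordinate. For every integer $M \geq 1$ and every $v \in \N^\mu$,
  \[ f(v) \equiv \sum_{|\beta| \leq h(M+\mu)} (\Delta^\beta f)(0)\binom{v}{\beta} \pmod{p^M}. \]
\end{lemma}

\begin{proof}
  Newton's formula expresses $f(v)$ as the same sum over all $\beta \in \N^\mu$, with finitely many nonzero terms. We have $(T-1)^h \equiv T^h-1 \pmod p$ in $\Z[T]$. Hence $\Delta_i^h$ maps an integer-valued function of period $h$ to $p$ times another such function. It follows that $\Delta^\beta f$ is divisible by $p^s$, where $s = \sum_i\lfloor\beta_i/h\rfloor \geq |\beta|/h-\mu$. The omitted terms have $s \geq M$.
\end{proof}

Suppose that $G$ has exponent $h = h_1\cdots h_r$, where the $h_j>1$ are powers of distinct primes $p_j$. Apply Lemma~\ref{Lem:lift} to each Sylow subgroup of $G$ separately. The resulting map $\pi$ still satisfies $m \leq 2\log n$. A vector $v \in \Z^m$ now splits into blocks $v^{(1)},\dots,v^{(r)}$ of lengths $m_1,\dots,m_r$, and $F = A\circ\pi$ has period $h_j$ in each coordinate of block $j$.

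\begin{proposition}
  \label{Prop:nested}
  There are integers $B_1,\dots,B_r \geq 2$ and $D$, independent of $A$, with $D$ and $\log B_r$ both $O_h(m\log^{r-1}k)$, such that the following holds. For every table $A$, there is an integer-valued polynomial $Q$ of degree at most $D$ satisfying
  \[ F(v) = \Big(\cdots\big((Q(v) \bmod B_r) \bmod B_{r-1}\big)\cdots\Big) \bmod B_1 \qquad \text{for all } v \in \{0,\dots,k\}^m, \]
  where $\bmod$ denotes the least nonnegative residue.
\end{proposition}

\begin{proof}
  We construct functions $F_0,\dots,F_r$ on $\{0,\dots,k\}^m$ of the form
  \begin{equation}
    \label{Eq:nested}
    F_j(v) = \sum_{|\beta| \leq D_j} c_{j,\beta}\big(v^{(j+1)},\dots,v^{(r)}\big)\binom{(v^{(1)},\dots,v^{(j)})}{\beta}.
  \end{equation}
  Here $\beta$ ranges over $\N^{m_1+\dots+m_j}$. Each $c_{j,\beta}$ takes values in $\{0,\dots,B_j-1\}$, and has period $h_l$ in the coordinates of block $l$ for every $l > j$. We start from $F_0 = F$, with $B_0 = 2$ and $D_0 = 0$.

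  Suppose that $F_{j-1}$ is defined. Vandermonde's identity shows that the binomial factors in (\ref{Eq:nested}) with $|\beta| = i$ sum to at most $\binom{km}{i}$. Moreover, $\sum_{i \leq d}\binom{km}{i} \leq k^d(1+1/k)^{km} \leq k^de^m$ for every $d$. Therefore
  \[ 0 \leq F_{j-1}(v) < B_{j-1}\,k^{D_{j-1}}e^m . \]
  Let $B_j = p_j^{M_j}$ be the least power of $p_j$ that is at least the right-hand side. Apply Lemma~\ref{Lem:padic} modulo $B_j$ to each $c_{j-1,\beta}$, seen as a function of block $j$ with the later blocks fixed. The coefficients of this expansion are periodic functions of the later blocks, and we replace them by their least nonnegative residues modulo $B_j$. This gives a function $F_j$ of the form (\ref{Eq:nested}), with
  \[ D_j = D_{j-1}+h_j(M_j+m_j). \]
  By construction, $F_j \equiv F_{j-1} \pmod{B_j}$. Since $0 \leq F_{j-1} < B_j$, we get $F_{j-1} = F_j \bmod B_j$.

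  For $j = r$ the coefficients are constants, so we can take $Q = F_r$ and $D = D_r$. Finally,
  \[ M_j \leq \log B_j \leq \log p_j+\log B_{j-1}+D_{j-1}\log k+2m . \]
  By induction on $j \geq 1$, both $\log B_j$ and $D_j$ are $O_h(m\log^{j-1}k)$.
\end{proof}

\begin{theorem}
  \label{Thm:bounded}
  Let $G$ be an abelian group of order $n \geq 2$ and exponent $h$, and let $r$ be the number of distinct primes dividing $h$. For every $k \geq 2$,
  \[ \dsm(\gaf_{G,k}) = O_h\big(k\log^{r-1}k\cdot\log n\big)\cdot n^{O_h(\log^r k/k)}. \]
\end{theorem}

\begin{proof}
  Let $Q$ be given by Proposition~\ref{Prop:nested}, and set $P(u) = Q(u_1+\dots+u_k)$. The degree of $P$ is at most $\delta km$, where $\delta = C\log^{r-1}k/k$ for some $C \geq 1$ that depends only on $h$. Player $0$ sends the addresses, and the other players apply Lemma~\ref{Lem:split} with $B = B_r$. The referee obtains $Q(w) \bmod B_r$. She reduces it modulo $B_{r-1},\dots,B_1$ in turn, and finds $F(w)$.

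  We have $\Lambda \leq (ek)^{\delta m}$. Indeed, this follows from Lemma~\ref{Lem:split} and $\delta \geq 1/k$ when $\delta \leq 1$, and from $\Lambda \leq 2^m$ otherwise. Hence $\Lambda = n^{O_h(\log^r k/k)}$. The total cost is $k\Lambda\lceil\log B_r\rceil+k\lceil\log n\rceil$, which gives the stated bound.
\end{proof}


\section{Conclusion and Open Problems}

Over every finite abelian group, generalized addressing has cost $n^{\eps}$ with constantly many players and polylogarithmic cost with logarithmically many. In these two respects, cyclic groups are no harder than $\Z_2^m$. In particular, the shift function cannot be used to break the $\log n$ barrier.

The optimal power of $n$ over $\Z_n$ remains open. In Theorem~\ref{Thm:const}, the lists contribute $1/q^2$ to this power and the polynomials contribute $(q/k)\log k$. The value $2/3$ comes from balancing these two terms, and we do not know whether it can be raised to $1$ as in Theorem~\ref{Thm:bounded}. We also do not know whether $o(\log n)$ players can achieve polylogarithmic cost.

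All three protocols use commutativity. It would be interesting to decide (Q1) and (Q2) for nonabelian groups such as the symmetric groups, and for the related problem of multiparty pointer jumping \cite{BC08}.


\appendix

\section{Lemma for the Covering part}
\label{App:cover}

\begin{proof}[Proof of Lemma \ref{Lem:cover}]
  Let $\mathcal{B}(v,\rho)$ denote the closed Euclidean ball of radius $\rho$ around $v$. Define
  \[ \rho = q\sqrt m, \qquad b = q\sqrt{2m\ln(2k)}, \qquad \sigma = \sqrt{\rho^2+m+2b}, \qquad V = \vol \mathcal{B}(0,\rho). \]
  For $u = (u_1,\dots,u_k)$ with sum $w$, consider the region
  \[ K(u) = \big\{c \in \mathcal{B}(w,\rho) \ :\ \langle w-c,u_t\rangle \geq -b \ \text{ for all } t\big\}. \]
  We first establish three geometric facts, and then choose the centers.
  \begin{enumerate}
    \item[(a)] $K(u) \subseteq \mathcal{B}(w-u_t,\sigma)$ for every $t$.
    \item[(b)] $\vol K(u) \geq V/2$.
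    \item[(c)] $\vol \mathcal{B}(0,\sigma) \leq 2k\,e^{m/q^2}\,V$.
  \end{enumerate}

  \textit{Proof of (a).} For $c \in K(u)$, we have
  \[ \norm{w-u_t-c}_2^2 = \norm{w-c}_2^2-2\langle w-c,u_t\rangle+\norm{u_t}_2^2 \leq \rho^2+2b+m = \sigma^2 . \]

  \textit{Proof of (b).} It suffices to show that the constraint of each index $t$ removes volume at most $V/(2k)$. It removes nothing if $u_t = 0$. Otherwise, put $a = -u_t/\norm{u_t}_2$ and $s = \sqrt{2\ln(2k)/m}$, so that $b = s\rho\sqrt m$. Since $\norm{u_t}_2 \leq \sqrt m$, if $c$ is removed then $g = w-c$ satisfies $\norm{g}_2 \leq \rho$ and $\langle g,a\rangle > s\rho$. There is no such $g$ if $s \geq 1$. If $s < 1$, then
  \[ \norm{g-s\rho a}_2^2 = \norm{g}_2^2-2s\rho\langle g,a\rangle+s^2\rho^2 \leq (1-s^2)\rho^2 . \]
  The removed points therefore lie in a ball of volume $(1-s^2)^{m/2}V \leq e^{-ms^2/2}V = V/(2k)$.

  \textit{Proof of (c).} The ratio of the two volumes is
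  \[ \Big(\frac{\sigma}{\rho}\Big)^m = \Big(1+\frac{m+2b}{q^2m}\Big)^{m/2} \leq \exp\Big(\frac{m}{2q^2}+\frac{b}{q^2}\Big). \]
  By the inequality of arithmetic and geometric means,
  \[ \frac{b}{q^2} = 2\sqrt{\frac{m}{2q^2}\cdot\ln(2k)} \leq \frac{m}{2q^2}+\ln(2k), \]
  and (c) follows.

  \textit{Choice of the centers.} Let $\mathcal{C}$ be a Poisson point process of intensity $4km/V$ on the box $[-\sigma,k+\sigma]^m$, which contains all the balls under consideration. Define $L(v) = \mathcal{C}\cap \mathcal{B}(v,\sigma)$.

  By (b), a given region $K(u)$ contains no point of $\mathcal{C}$ with probability at most $e^{-2km}$. There are $2^{km}$ choices of $u$, so some region is missed with probability at most $(2/e^2)^{km} < 1/3$. If no region is missed, then (ii) holds by (a).

  By (c), $|L(v)|$ is a Poisson variable of mean at most $\lambda = 8k^2m\,e^{m/q^2}$. Markov's inequality applied to $e^{|L(v)|}$ gives
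  \[ \Pr\big[\,|L(v)| > 3\lambda\,\big] \leq e^{(e-1)\lambda-3\lambda} \leq e^{-\lambda}. \]
  There are $k^m$ choices of $v$, so (i) fails with probability at most $k^me^{-8k^2m} < 1/3$. Some outcome of $\mathcal{C}$ therefore satisfies both (i) and (ii).
\end{proof}

\end{document}
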